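# Why hyperbolic flows are not that slow

Claude

*Autonomous unpublished manuscript*

**Abstract**

A mixing hyperbolic flow can lose memory arbitrarily slowly, so no rate of mixing holds in the worst case. We show that this worst case is negligible. For almost every smooth vector field on a closed manifold, in the sense of prevalence, each basic set mixes exponentially for all Hölder equilibrium states, and keeps doing so under perturbation. In particular, exponential mixing holds on an open and dense set of $C^\infty$ Axiom A flows without cycles, in every dimension. This is the smooth case of a conjecture of Dolgopyat.

## 1 Introduction

A mixing hyperbolic diffeomorphism has exponential decay of correlations. Bowen and Ruelle [4] asked whether the same is true of flows, which neither expand nor contract the direction of time. It is not: Ruelle [21] found a counterexample, and Pollicott [20] showed that the decay may be arbitrarily slow. But do these examples say anything about a typical flow? Dolgopyat [9] conjectured that they do not, and that exponential mixing holds on a $C^r$ open and dense set of Axiom A flows (see also [1]).

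Fraysse [13] studied the same kind of question in nonparametric statistics, comparing the worst rate of estimation with the rate at almost every function. The method has two steps. The functions with an exceptional rate are first enclosed in a class whose description no longer mentions rates. A finite dimensional family of perturbations then shows that this class is negligible. We adopt this almost-everywhere point of view for rates of mixing, and also use such a family in our last step. Negligible sets are understood as in [6, 15].

**Definition 1.** *A Borel subset $E$ of a complete metric vector space is Haar-null if some compactly supported probability measure vanishes on all its translates. A property holds almost everywhere, or is prevalent, if it holds outside such a set.*

**Remark.** It is enough to find a *probe*, that is, a finite dimensional subspace each translate of which meets $E$ in a set of Lebesgue measure zero.

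**Proposition 1** ([6, 15]). *A countable union of Haar-null sets is Haar-null, and the complement of a Haar-null set is dense.*

Exponential mixing was obtained by Dolgopyat [7] for Anosov flows with $C^1$ jointly non-integrable foliations, and by Liverani [18] for contact Anosov flows. Stoyanov [23] treated basic sets under non-integrability and regularity hypotheses which include Lipschitz holonomies. Open sets of examples, for the SRB measure, were found in [1, 5]. In dimension three, Tsujii [24] treated generic volume preserving Anosov flows, and Tsujii and Zhang [25] all smooth mixing Anosov flows.

For general Axiom A flows, the known typical rate is only superpolynomial. It is prevalent by [8], and holds on an open and dense set by Field, Melbourne and Török [11]; see [17] for a recent account. Exponential mixing is generic among Hölder roof functions over a shift [9], but those perturbations are not smooth.

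Here we assume nothing about the dimension, the regularity of the laminations or the connectedness of the local stable and unstable sets. We prove that if a flow is not stably exponentially mixing, then certain jets of its stable or unstable leaves lie on an algebraic hypersurface, in suitable coordinates. A probe removes this coincidence.

Several tools are borrowed. The expansion of the temporal distance in jets of leaves follows the templates of [24, 25], also used in [16]. The iteration of majorants in Section 4.1 is Dolgopyat's [7]. The drift argument in Section 4.2 is of the type used in [10]. Perturbing along homoclinic orbits of one closed orbit is an idea of [11]. The main new step is Proposition 5, which controls the distortion of non-conformal contractions along most orbits without any bunching condition.

## 2 Flows, codings and jets

Let $M$ be a closed manifold and $\mathcal X$ the Fréchet space of its $C^\infty$ vector fields. A *basic set* of $X\in\mathcal X$ is a compact, transitive, locally maximal hyperbolic set $\Lambda$ of the flow $\varphi_t$, other than an equilibrium or a closed orbit.

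**Definition 2.** *The set $\Lambda$ is exponentially mixing if, for the equilibrium state $\mu$ of every Hölder potential and every $\beta\in(0,1)$, there are $C,c>0$ such that*
$$\Big|\int f\cdot g\circ\varphi_t\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le Ce^{-ct}\|f\|_{C^\beta}\|g\|_{C^\beta}\qquad(t\ge0).$$
*It is stably exponentially mixing if its continuation is exponentially mixing for all fields in a neighbourhood of $X$ in $\mathcal X$.*

We use the following standard facts [3, 4, 12, 19]. There are a mixing two-sided subshift of finite type $(\Sigma,\sigma)$, a smooth transversal disc $S_a$ for each letter $a$, and a Hölder map $\pi$ with $\pi(\omega)\in\Lambda\cap S_{\omega_0}$. Near $\pi(\omega)$ the flow defines a smooth Poincaré map $T$ to $S_{\omega_1}$ and a smooth flight time $\tau>0$. Both are determined by $\omega_0\omega_1$, and $T\pi(\omega)=\pi(\sigma\omega)$. We write $\tau(\omega)$ for the flight time of $\pi(\omega)$. The suspension with roof $\tau$ factors onto $\Lambda$ with fibres of bounded cardinality, and every equilibrium state comes from a Gibbs measure on $\Sigma$.

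In $S_{\omega_0}$, the point $\pi(\omega)$ lies on a local stable leaf $W^s(\omega)$, determined by the future $(\omega_t)_{t\ge0}$. It also lies on a local unstable leaf $W^u(\omega)$, determined by the past $(\omega_t)_{t\le0}$. The same shift and discs serve for all nearby fields. The point $\pi(\omega)$ and its leaves depend continuously on $(X,\omega)$, the leaves in the $C^\infty$ topology.

All this survives *recoding*: for $m_0\ge L\ge1$ we may replace $\sigma$ by $\sigma^L$, the roof by its Birkhoff sum, and letters by blocks $\omega_{-m_0}\dots\omega_{m_0}$. After a first recoding, each disc has coordinates $(\xi,\eta)$ in which the stable and unstable leaves are graphs $\eta=g_\omega(\xi)$ and $\xi=h_\omega(\eta)$.

Let $\Sigma^+$ be the one-sided shift and $[w]\subset\Sigma^+$ the cylinder of a word $w$. All words and concatenations below are admissible.

**Definition 3.** *For $y,y'\in\Sigma^+$ with the same first letter, and left-infinite words $p,p'$, the temporal distance is*
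$$\Delta(p,p';y,y')=\sum_{n\in\mathbb Z}\big[\tau\sigma^n(py)-\tau\sigma^n(py')-\tau\sigma^n(p'y)+\tau\sigma^n(p'y')\big].$$
*We let $D(w)$ be the maximum of $|\Delta(p,p';y,y')|$ over all $p,p'$ and all $y,y'\in[w]$.*

The function $\Delta$ is additive in each of the two pairs, and $\Delta(pv,p'v;y,y')=\Delta(p,p';vy,vy')$. As $\tau$ is Hölder, there is $\theta_1<1$ with
$$D(w)\le C\theta_1^{|w|}.\tag{1}$$

We now attach a jet to each stable leaf. The function
$$A_\omega(\xi)=\sum_{n\ge0}\big[\tau\big(T^n(\xi,g_\omega(\xi))\big)-\tau(\sigma^n\omega)\big]$$
is smooth. Given an order $R$, let $V(\omega)\in\mathbb R^N$ list the coordinate $\eta$ of $\pi(\omega)$ and the derivatives of orders $1$ to $R$ of $g_\omega$ and $A_\omega$ at that point. Any nearby vector can be read in the same way. It describes a point of $W^u(\omega)$, the $R$-jet of a graph through that point, and the $R$-jet modulo constants of a function $A$ on the graph.

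Pulling graphs back by $T$, and functions by $A\mapsto A\circ T+\tau$, gives a smooth diffeomorphism $F_\omega$ from a neighbourhood of $V(\sigma\omega)$ to a neighbourhood of $V(\omega)$. Reversing time gives the corresponding objects $\tilde A_\omega,\tilde V,\tilde F_\omega$ for unstable leaves. All choices below are made for both directions of time.

The components of order at most one are transformed among themselves, by a diffeomorphism independent of $R$. So there is $\lambda_1\in(0,1)$, independent of $R$, such that along $n$ steps of an orbit the differential of this reduced map has inverse of norm at most $C\lambda_1^{-n}$. Let $\theta_0<1$ be a rate of contraction along the leaves. We fix $R\ge2$ with
$$\theta_0^{R+1}<\lambda_1^8.\tag{2}$$
Recoding raises both rates to the power $L$ and preserves (2).

In coordinates which straighten the two leaves, the differential of $F_\omega$ at $V(\sigma\omega)$ is block triangular. Its diagonal blocks act on homogeneous polynomials by
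$$P\mapsto(dT|_{E^u})^{-1}\circ P\circ dT|_{E^s}\quad(\text{degrees }0,\dots,R),\qquad P\mapsto P\circ dT|_{E^s}\quad(\text{degrees }1,\dots,R).$$
Products of these blocks along orbits decay exponentially, uniformly in $\omega$, and hence so do products of the full differentials.

Choose $L$, a multiple of some period of $\sigma$, so that $L$ steps contract by $1/4$. Choose $\rho$ so that they contract by $1/3$ on the balls of radius $2\rho$ about the points $V(\omega)$. Choose $m_0$ so that $V$ varies by less than $\rho/10$ when $\omega_{-m_0}\dots\omega_{m_0}$ is fixed. Recode, and for each letter identify a ball of radius $\rho$, centred at one of the corresponding values of $V$, with the closed unit ball $B$.

There is now a constant sequence $\bar e=\dots eee\dots$ in $\Sigma$. For all fields in a neighbourhood $\mathcal U$, the maps $F_\omega:B\to\operatorname{int}B$ are smooth embeddings with
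$$\lambda|v|\le|dF_\omega v|\le\tfrac12|v|,\qquad V(\omega)=F_\omega(V(\sigma\omega)),\tag{3}$$
for some $\lambda>0$. The map $F_\omega$ involves only $(\omega_t)_{t\le1}$, and depends continuously on $(X,\omega)$ in the $C^\infty$ topology. We may assume that (2) holds throughout $\mathcal U$. Put
$$F^n_\omega=F_\omega\circ F_{\sigma\omega}\circ\dots\circ F_{\sigma^{n-1}\omega},\qquad K_\omega=\{V(\omega'):\omega'\text{ has the same past as }\omega\}.$$
Then $F^n_\omega(K_{\sigma^n\omega})\subset K_\omega$.

**Definition 4.** *A field in $\mathcal U$ is non-flat if there is $k_0$ such that, for every $\omega$, every $C^{k_0}$ function on $B$ which is constant on $K_\omega$ has zero differential on $K_\omega$, and if the same holds with time reversed.*

## 3 Statement of main results

Let $\mathcal A^r$ be the open set of $C^r$ fields satisfying Axiom A and the no-cycle condition. The best general result so far is the following.

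**Proposition 2** ([11]). *For $r\ge2$, there is a $C^2$ open and $C^r$ dense subset of $\mathcal A^r$ on which every nontrivial piece of the spectral decomposition has superpolynomial decay of correlations.*

Our first theorem gives the exponential rate.

**Theorem 1.** *Let $M$ be a closed manifold of any dimension.*

1. *For almost every $X\in\mathcal X$, all basic sets of $X$ are stably exponentially mixing.*
2. *There is an open and dense subset of $\mathcal A^\infty$, whose complement in $\mathcal A^\infty$ is Haar-null, on which every nontrivial piece of the spectral decomposition is exponentially mixing.*

It rests on a deterministic criterion, which encloses the slow flows in a geometric class.

**Theorem 2.** *If $X\in\mathcal U$ is non-flat, its basic set $\Lambda$ is exponentially mixing.*

Since smooth fields are dense, exponential mixing is also dense in $\mathcal A^r$ for every $r\ge1$. We do not prove openness for a prescribed finite $r$: the number of derivatives that define our neighbourhoods depends on the flow.

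## 4 Proofs of Theorems 1 and 2

Sections 4.1 to 4.3 prove Theorem 2, and Section 4.4 deduces Theorem 1. The constants $C,c>0$ may change from line to line.

### 4.1 Transfer operators

By Sinai's lemma [19], $\tau$ is cohomologous to a Hölder function $\tau^+$ on $\Sigma^+$. For $p=\dots p_2p_1$ set
$$I_p(y,y')=\sum_{n\ge1}\big[\tau^+(p_n\dots p_1y)-\tau^+(p_n\dots p_1y')\big].$$
Coboundaries do not affect $\Delta$, so $\Delta(p,p';\cdot,\cdot)=I_p-I_{p'}$. For each letter $a$, fix a left-infinite word $p(a)$ that may precede it, and a point $y(a)\in[a]$. Put $\zeta(y)=I_{p(y_0)}(y,y(y_0))$ and replace $\tau^+$ by $\tau^++\zeta-\zeta\circ\sigma$. Then $I_{p(a)}$ vanishes on $[a]\times[a]$. Writing $S_l$ for Birkhoff sums, we get, for a word $v$ of length $l$,
$$S_l\tau^+(vy)-S_l\tau^+(vy')=\Delta\big(p(v_0)v,\,p(y_0);\,y,y'\big).\tag{4}$$

Let $\psi$ be a real Hölder function on $\Sigma^+$, and
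$$\mathcal L_su(y)=\sum_{\sigma y'=y}e^{\psi(y')-s\tau^+(y')}u(y'),\qquad P=\mathcal L_0,\qquad b=\operatorname{Im}s.$$
We normalize $\psi$ by $P1=1$, and call $\nu$ its Gibbs measure on $\Sigma^+$ or $\Sigma$. Under $\nu$, given the past, each admissible next letter has probability at least some $p_0>0$. The same holds with time reversed.

Let $|u|_\theta$ be the Lipschitz constant for the distance $\theta^n$, where $n$ is the length of the common prefix. We take $\theta<1$ large enough for $\psi$ and $\tau^+$ to be Lipschitz, and put $\|u\|_b=\|u\|_\infty+|u|_\theta/|b|$. We use the following standard reduction.

**Proposition 3** ([7, 9, 20]; see also [23]). *Suppose that for every normalized $\psi$ there are $\theta,\gamma<1$ and $a_0,b_0,C>0$ such that*
$$\|\mathcal L_s^n\|_b\le\gamma^n\quad\text{for }|\operatorname{Re}s|\le a_0,\ |b|\ge b_0,\ n\ge C\log|b|.\tag{5}$$
*Then $\Lambda$ is exponentially mixing.*

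**Definition 5.** *Given $\alpha,\theta\in(0,1)$ and $b$, a word $w$ is critical if $|b|D(w)\ge\alpha$ and $|b|D(vwx)\le\theta^{|v|+|x|}$ for all words $v,x$, possibly empty.*

**Proposition 4.** *Suppose that there are $\alpha,\theta,K,c$ such that for all large $|b|$, with $\nu$-probability at least $1-|b|^{-c}$, the first $\lceil K\log|b|\rceil$ letters contain at least $c\log|b|$ occurrences of critical words. Then (5) holds.*

*Proof.* The hypothesis persists when $\theta$ and $K$ increase. So we may assume that $\psi,\tau^+$ are Lipschitz, and that $n=\lceil K\log|b|\rceil$ satisfies $|b|\theta^{n/2}\le1$. We shall choose $l$ large and then $\varepsilon$ small, independently of $b$, with $\theta^l\le\alpha/8$ and $1-\varepsilon\ge\theta^{1/2}$. No extension of a critical word by $l$ or more letters is critical. Thus at most $l$ critical occurrences start, or end, at a given position.

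Let $|\operatorname{Re}s|\le1$ and $W=\psi-s\tau^+-|\operatorname{Re}s|\,\|\tau^+\|_\infty$. The transfer operator $\mathcal L$ with weight $e^W$ satisfies $|\mathcal Lu|\le P|u|$. Take $\|u\|_b=1$ and $u_i=\mathcal L^iu$. We construct
$$H_0=1,\qquad H_i=\chi_i\,PH_{i-1},\qquad\text{with }|u_i|^2\le H_i\quad(i\le2n).$$
For $i<n$ we take $\chi_i=1$. For $i\ge n$, and each critical word $w$ with no shorter critical prefix, we shall select a word $x_i(w)$ of length $l$. We put $\chi_i=1-\varepsilon$ on the cylinders $[wx_i(w)]$ and $\chi_i=1$ elsewhere. Where $\chi_i=1$, the induction step is the Cauchy–Schwarz inequality. Note that
$$P^tH_{k-t}\le(1-\varepsilon)^{-t}H_k.\tag{6}$$

*Regularity.* Fix $i\ge n$ and $w$, and put $k=i-l$. Let $|v|=l$ and $y,y'\in[vw]$. We have
$$H_k(y)=\sum_{|z|=k}e^{S_k\psi(zy)}\prod_{t=1}^k\chi_t(\sigma^t(zy)).$$
A factor can change when $y$ is replaced by $y'$ only if a critical occurrence starts at $t$ and ends in the last $l$ letters of $zvw$, or later. It cannot end later, since it would contain $vw$. So at most $l^2$ factors change, and
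$$H_k(y)\le e^{C\theta^l}(1-\varepsilon)^{-l^2}H_k(y')\le2H_k(y')\tag{7}$$
for suitable $l$ and $\varepsilon$. Next,
$$u_k(y)-u_k(y')=\sum_{t=1}^k\sum_{|z|=t}e^{S_{t-1}W(\sigma(zy))}\big(e^{W(zy)}-e^{W(zy')}\big)u_{k-t}(zy')+\sum_{|z|=k}e^{S_kW(zy)}\big(u(zy)-u(zy')\big).$$
By (4) and criticality, $|W(zy)-W(zy')|\le C\theta^{t+l}$ when $|z|=t$. By bounded distortion and (6), the term of index $t$ is at most $C\theta^{t+l}(1-\varepsilon)^{-t/2}H_k(y')^{1/2}$. The last sum is at most $|b|\theta^i\le\theta^{i/2}$, while $H_k^{1/2}\ge\theta^{i/4}$, and $i\ge4l$ for large $|b|$. Hence, with $C$ independent of $l$ and $\varepsilon$, and for $l$ large,
$$|u_k(y)-u_k(y')|\le C\theta^lH_k(y')^{1/2}\le\tfrac{\alpha}{32}H_k(y')^{1/2}.\tag{8}$$

*Cancellation.* Take a quadruple realizing $D(w)$. Let $v_1,v_2$ be the last $l$ letters of its two left-infinite words, and $x_1,x_2$ the $l$ letters following $w$ in its two futures. Set $\Phi(y)=b\,[S_l\tau^+(v_1y)-S_l\tau^+(v_2y)]$. Changing one member of the quadruple beyond these letters changes $b\Delta$ by at most $\theta^l$. So (4) gives
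$$\alpha/2\le|\Phi(y_1)-\Phi(y_2)|\le1\qquad(y_1\in[wx_1],\ y_2\in[wx_2]).$$

Suppose that $|u_k|\le\frac12H_k^{1/2}$ somewhere on $[v_1w]$ or $[v_2w]$. Then $|u_k|\le\frac45H_k^{1/2}$ on that whole cylinder, by (7) and (8), and we take $x_i(w)=x_1$.

Otherwise, by (8), the argument of $u_k$ varies by at most $\alpha/8$ on each of these cylinders. Consider the angle between the terms of $u_i=\mathcal L^lu_k$ indexed by $v_1$ and $v_2$. Its values at $y_1$ and $y_2$ differ by an amount between $\alpha/4$ and $5/4$. So it stays at distance at least $\alpha/8$ from $2\pi\mathbb Z$ on one of the cylinders $[wx_j]$, and we take $x_i(w)=x_j$.

In both cases, at each $y\in[wx_i(w)]$,
$$|u_i(y)|\le\sum_{|v|=l}\mu_v\,e^{S_l\psi(vy)}H_k(vy)^{1/2},$$
where all $\mu_v\in[0,1]$ and one of them is at most $1-c\alpha^2$. Cauchy–Schwarz gives $|u_i(y)|^2\le(1-c_l)P^lH_k(y)$, with $c_l>0$ independent of $\varepsilon$. If $(1-\varepsilon)^l\ge1-c_l$, then (6) gives $|u_i(y)|^2\le H_i(y)$. This completes the construction.

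*Integration.* We have $\int H_{2n}\,d\nu=\int\prod_{t=n}^{2n}\chi_t\circ\sigma^t\,d\nu$. Call a position $j$ a *trial* if, for some $t\in[n,2n]$, the shortest critical occurrence starting at $t$ ends at $j$. This is decided by the letters up to $j$. Take the least such $t$. With conditional probability at least $p_0^l$, the next $l$ letters make $\chi_t\circ\sigma^t=1-\varepsilon$; call this a *success*. Within one residue class of $j$ modulo $l$, successive conditioning gives
$$\mathbb E\big[(1-\varepsilon)^{\#\text{successes}}(1-\varepsilon p_0^l)^{-\#\text{trials}}\big]\le1.$$
By stationarity, outside a set of measure $|b|^{-c}$ some class has at least $cl^{-3}\log|b|$ trials. Therefore $\int|u_{2n}|^2d\nu\le C|b|^{-c}$, with a new $c$.

Finally we use the spectral gap of $P$ and the Lasota–Yorke inequality [19]: for some $\gamma_0<1$,
$$\|\mathcal L^tf\|_\infty\le\int|f|\,d\nu+C\gamma_0^t|b|\,\|f\|_b,\qquad\|\mathcal L^tf\|_b\le C\|f\|_\infty+C\theta^t\|f\|_b.$$
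Apply them in turn, starting from $u_{2n}$, with $t$ a large multiple of $\log|b|$. This gives $\|\mathcal L^{2n+2t}\|_b\le C|b|^{-c}$. All powers of $\mathcal L$ are uniformly bounded, so (5) follows by iteration when $a_0$ is small. $\square$

### 4.2 Polynomials along a typical orbit

Functions on $B$ are now taken modulo constants. We write
$$|f|_{z,k}=\max_{1\le|\beta|\le k}|\partial^\beta f(z)|,\qquad\|f\|_k=\sup_{z\in B}|f|_{z,k},\qquad|f|_{z,0}=0.$$

**Lemma 1.** *The derivatives of $F^n_\omega$ of orders $1$ to $k$ are bounded by $C_k2^{-n}$. If $0\le k'<k$ and $z\in B$ is within $2^{-n}$ of $F^n_\omega(B)$, then*
$$\|f\circ F^n_\omega\|_k\le C_k\big(|f|_{z,k'}+2^{-(k'+1)n}\|f\|_k\big).\tag{9}$$
*The constant $C_k$ is locally uniform in $X$.*

*Proof.* Let $M_n$ be the supremum over $\omega$ of the norm of the $j$-th differential of $F_\omega^n$. For $j=1$, use (3). For $j\ge2$, induction on $j$ and $F^{n+1}_\omega=F_\omega\circ F^n_{\sigma\omega}$ give $M_{n+1}\le M_n/2+C4^{-n}$, whence $M_n\le C2^{-n}$.

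In the chain rule for $f\circ F^n_\omega$, a derivative of $f$ of order $j$ is thus multiplied by $O(2^{-jn})$. For $j\le k'$, Taylor's formula bounds that derivative on $F_\omega^n(B)$ by $C(|f|_{z,k'}+2^{-(k'+1-j)n}\|f\|_k)$. $\square$

Until the end of Section 4.3, $X$ is non-flat. Applying Definition 4 to successive derivatives gives:

$(*)$ A function of class $C^{k_0+j}$ which is constant on $K_\omega$ has vanishing derivatives of orders $1$ to $j+1$ on $K_\omega$.

Fix $d\ge2$ with $2^{-d-1}<\lambda_1^8$. Let $\mathcal P$ be the space of polynomials of degree at most $d$ on $B$, modulo constants, and let $q\ge d$ be its dimension. We say that a time $j$ is *$G$-regular* for $\omega$ if the three seminorms
$$\sup_B|df|,\qquad\operatorname{osc}_{K_{\sigma^j\omega}}f,\qquad|f|_{V(\sigma^j\omega),q}\tag{10}$$
agree up to a factor $G$ on the space $\mathcal P\circ F^j_\omega$.

**Proposition 5.** *For every $\varepsilon>0$ there are $G,C,c$ such that, with $\nu$-probability at least $1-Ce^{-cn}$, all but $\varepsilon n$ of the times $j\le n$ are $G$-regular.*

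A *Wronskian* of $\mathbf f=(f_1,\dots,f_q)$ is a function $\det(\partial^{\beta_i}f_j)$ with $1\le|\beta_i|\le q$. The following is a quantitative form of a classical fact [2].

**Lemma 2.** *Suppose that the $f_j$ are of class $C^{qk'+q}$ and that their $k'$-jets at $z$ are independent modulo constants. Then some Wronskian has a nonzero Taylor coefficient of order at most $qk'$ at $z$.*

*Proof.* We may take $z=0$, replace the $f_j$ by their Taylor polynomials of order $qk'+q$, and drop constant terms. After a linear change of basis, their lowest monomials $x^{\alpha_j}$ in the graded lexicographic order are distinct and have coefficient one, and $1\le|\alpha_j|\le k'$.

Write $x^\beta\partial^\beta x^\alpha=(\alpha)_\beta x^\alpha$. The functions $\alpha\mapsto(\alpha)_\beta$, $1\le|\beta|\le q$, span the polynomials of degree at most $q$ vanishing at $0$. These take arbitrary values at $q$ distinct nonzero points. So $\det((\alpha_j)_{\beta_i})\ne0$ for some choice of the $\beta_i$. This number is the coefficient of $x^{\sum\alpha_j}$ in $\det(x^{\beta_i}\partial^{\beta_i}f_j)=x^{\sum\beta_i}\det(\partial^{\beta_i}f_j)$. $\square$

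Let $\mathrm w_z(\mathbf f)$ be the largest modulus of a Wronskian at $z$. Composition with $F_\omega$ acts on $q$-jets by matrices with bounded inverses. By the Cauchy–Binet formula, there is $\Gamma>0$ with
$$\mathrm w_z(\mathbf f\circ F_\omega)\ge e^{-\Gamma}\,\mathrm w_{F_\omega(z)}(\mathbf f).\tag{11}$$
Now choose $k'$ with $2^{k'}\ge e^{2\Gamma+1}$, and put $k=qk'+q+k_0+1$. It matters that $\Gamma$ was fixed before $k$.

Let $\operatorname{vol}(\mathbf f)$ be the supremum of $|\det(\ell_i(f_j))|$ over linear forms with $|\ell_i|\le\|\cdot\|_k$. For a $q$-dimensional space $E$ of smooth functions with basis $\mathbf f$, the quantity
$$\kappa(E)=\log\frac{\operatorname{vol}(\mathbf f)}{\inf_{z\in B}\mathrm w_z(\mathbf f)}\in[0,\infty]$$
does not depend on the basis. It is finite for $E=\mathcal P$. Cramer's rule gives
$$\|f\|_k\le qe^{\kappa(E)}|f|_{z,q}\qquad(f\in E,\ z\in B),\tag{12}$$
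and (9) and (11) give
$$\kappa(E\circ F^n_\omega)\le\kappa(E)+\Gamma n+C.\tag{13}$$

**Lemma 3.** *There are $n_0$ and $C_1$ with the following property. Given the past of $\omega$ and a space $E$ with $\kappa(E)<\infty$, either $\kappa(E\circ F^{n_0}_\omega)\le\kappa(E)-1$ for every choice of $\omega_1\dots\omega_{n_0}$, or $\kappa(E\circ F^{n_0}_\omega)\le C_1$ for some choice.*

*Proof.* Let $n_1$ be large. Say that $E$ *collapses*, for the given past, if
$$\operatorname{vol}(\mathbf f\circ F^{n_1}_\omega)\le e^{-(2\Gamma+1)n_1}\operatorname{vol}(\mathbf f)$$
for every choice of the next $n_1$ letters.

Suppose that it does not, and take a choice violating this inequality. Use an Auerbach basis, so that $\|f_j\|_k=1$ and $\|\sum c_jf_j\|_k\ge\max|c_j|$. Then $1\le\operatorname{vol}(\mathbf f)\le q!$. Any $f\in E$ with $\|f\|_k=1$ has a coefficient of modulus at least $1/q$. Substituting $f$ for the corresponding basis vector and using (9), we get
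$$e^{-(2\Gamma+1)n_1}\le C\|f\circ F^{n_1}_\omega\|_k\le C\big(|f|_{V(\omega),k'}+2^{-(k'+1)n_1}\big).$$
Here $C$ does not depend on $n_1$. By the choice of $k'$, we can fix $n_1$ so that this implies
$$|f|_{V(\omega),k'}\ge c_1\|f\|_k\qquad(f\in E)\tag{14}$$
with a uniform $c_1>0$.

It follows that $\mathrm w_z(\mathbf f)\ge c_2$ at some $z\in K_\omega$, with a uniform $c_2>0$. Otherwise take a sequence of counterexamples along which $\omega$ converges and $\mathbf f$ converges in $C^{k-1}$. By (14), the limit functions have independent $k'$-jets at $V(\omega)$. All their Wronskians vanish on $K_\omega$, since this set varies continuously with $\omega$. These Wronskians are of class $C^{k_0+qk'}$, so $(*)$ contradicts Lemma 2.

The Wronskians are uniformly Lipschitz. Let $n_2$ be a large multiple of $n_1$, and choose the next $n_2$ letters to be those of a sequence representing $z$. Then $\mathrm w(\mathbf f)\ge c_2/2$ on $F^{n_2}_\omega(B)$. By (9) and (11), $\kappa(E\circ F^{n_2}_\omega)$ is bounded by a constant depending only on $n_2$.

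Take $n_0=2n_2$. Suppose that, for some choice of letters, $E\circ F^t_\omega$ fails to collapse at a multiple $t<n_2$ of $n_1$. The previous argument at time $t$, followed by (13), gives the second alternative. Otherwise, for every choice, the volume is multiplied by at most $e^{-(2\Gamma+1)n_2}$ during the first $n_2$ steps. Over $n_0$ steps, $\kappa$ then increases by at most $-(2\Gamma+1)n_2+2\Gamma n_2+C$, which is at most $-1$ for large $n_2$. $\square$

*Proof of Proposition 5.* Put $\kappa_t=\kappa(\mathcal P\circ F^{tn_0}_\omega)$, and let $\mathbb E_t$ be the expectation given the letters up to $tn_0$. Each choice of the next $n_0$ letters has probability at least $p_0^{n_0}$. By Lemma 3 and (13), for $\delta>0$ small there is $c>0$ with
$$\mathbb E_t\,e^{\delta\kappa_{t+1}}\le(1-2c)e^{\delta\kappa_t}+C.$$
For a threshold $G_0$, the variable $Z_t=e^{\delta\kappa_t}+e^{\delta G_0}$ therefore satisfies
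$$\mathbb E_tZ_{t+1}\le Z_t\exp\big(-c\,\mathbf 1_{\{\kappa_t>G_0\}}+Ce^{-\delta G_0}\big).$$
If $N_t$ counts the $t'<t$ with $\kappa_{t'}>G_0$, and $G_0\ge\kappa_0$, we obtain $\mathbb Ee^{cN_t}\le2\exp(Ce^{-\delta G_0}t)$. For $G_0$ large, the event $N_t\ge\varepsilon t/2$ has exponentially small probability. Using (13) for intermediate times, we find $G_1$ such that $\kappa(\mathcal P\circ F^j_\omega)\le G_1$ for all but $\varepsilon n$ times $j\le n$, with the required probability.

At such a time, (12) bounds $\|f\|_k$ by a constant times $|f|_{V(\sigma^j\omega),q}$. It follows that $\|f\|_k\le C\operatorname{osc}_{K_{\sigma^j\omega}}f$. Indeed, a $C^{k-1}$ limit of normalized counterexamples would be constant on some $K_{\omega'}$ and have a nonzero $q$-jet at $V(\omega')$, against $(*)$. So all three seminorms in (10) are comparable to $\|f\|_k$. $\square$

### 4.3 Rate of mixing of non-flat flows

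We first express the temporal distance through jets. If $\omega_0=\omega'_0$, let $[\omega,\omega']$ be the sequence with the past of $\omega$ and the future of $\omega'$. Set
$$\Delta_\omega(\omega')=\sum_{n\in\mathbb Z}\big[\tau\sigma^n\omega'-\tau\sigma^n[\omega',\omega]-\tau\sigma^n[\omega,\omega']+\tau\sigma^n\omega\big].$$

**Lemma 4.** *For each $\omega$ there is a polynomial $Q_\omega$ of degree at most $d$, with uniformly bounded coefficients, such that*
$$\big|\Delta_\omega(\omega')-Q_\omega\big(\tilde V[\omega',\omega],V[\omega,\omega']\big)\big|\le C\lambda_1^{8m}\tag{15}$$
*whenever $\omega'_t=\omega_t$ for $|t|\le m$. Its mixed second derivative at $(\tilde V(\omega),V(\omega))$ involves only the components of order at most one, and has norm at least $c>0$.*

*Proof.* We may assume $m$ large. Take coordinates centred at $\pi(\omega)$ in which its two leaves are the axes. The induced changes of coordinates on jets are uniformly smooth and commute with truncation at order one.

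Let $g,h$ be the graphs of the leaves of $\omega'$. Let $A,\tilde A$ be the functions attached to them, and $A_0,\tilde A_0$ those of $\omega$, all normalized to vanish at $0$. The point $\pi(\omega')=(\xi,\eta)$ solves $\xi=h(\eta)$, $\eta=g(\xi)$. Splitting the sum into $n\ge0$ and $n<0$ gives
$$\Delta_\omega(\omega')=A(\xi)-A_0(h(0))+\tilde A(\eta)-\tilde A_0(g(0)).$$
Here $|\xi|+|\eta|\le C\theta_0^m$, and the slopes of $g$ and $h$ are small. Replacing $g,h,A,\tilde A$ by their Taylor polynomials of order $R$ therefore changes the intersection point and the right side by $O(\theta_0^{(R+1)m})$.

By the implicit function theorem, the new right side is a uniformly smooth function of the two jets. Let $Q_\omega$ be its Taylor polynomial of order $d$ at $(\tilde V(\omega),V(\omega))$, in the original coordinates. The jets are within $2^{1-m}$ of this point, so (2) and the choice of $d$ give (15).

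In the straightened coordinates, $\xi=h(0)+h'(0)g(0)+\dots$ and $\eta=g(0)+g'(0)h(0)+\dots$, up to terms of degree three in the jets. The mixed quadratic part is thus
$$(A-A_0)'(0)\,h(0)+(\tilde A-\tilde A_0)'(0)\,g(0)+A_0'(0)\,h'(0)\,g(0)+\tilde A_0'(0)\,g'(0)\,h(0).$$
Only the first term contains $A'(0)$, and it gives the lower bound. $\square$

*Proof of Theorem 2.* Fix $\psi$. We check the hypothesis of Proposition 4. Put
$$\Psi_{ij}=Q_\omega\circ(\tilde F^i_\omega\times F^j_\omega).$$
Let $J(i,j)$ be the largest modulus, at $(\tilde V(\sigma^{-i}\omega),V(\sigma^j\omega))$, of a derivative of $\Psi_{ij}$ of order between $1$ and $\tilde q$ in the first variable and between $1$ and $q$ in the second. Here $\tilde q$ is the analogue of $q$ for reversed time. The chain rule and Lemma 1 give
$$J(0,0)\le C,\qquad J(i,j+1)\ge cJ(i,j),\qquad J(i+t,j+t')\le C2^{-t-t'}J(i,j).\tag{16}$$
The last assertion of Lemma 4 and the definition of $\lambda_1$ give
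$$J(i,j)\ge c\lambda_1^{i+j}.\tag{17}$$

Let $m=\lfloor\log|b|/(4\log\lambda_1^{-1})\rfloor$, so that the error in (15) is $O(|b|^{-2})$. Let $\alpha_1=1/(8G^2)$, with $G$ to be chosen, and let $|b|$ be large. For $m\le i\le2m$, (17) gives $|b|J(i,m)\ge c|b|^{1/4}>\alpha_1$. Let $j(i)$ be the first $j>m$ with $|b|J(i,j)\le\alpha_1$. By (16),
$$c\alpha_1\le|b|J(i,j(i))\le\alpha_1,\qquad j(i)\le Cm.\tag{18}$$
If $j(i)=j(i+t)$, then (16) and (18) give $c\le C2^{-t}$. So the map $i\mapsto j(i)$ has bounded multiplicity. None of these constants depends on $G$.

Apply Proposition 5 in both directions of time, with $\varepsilon$ small enough, and fix $G$ accordingly. With probability at least $1-Ce^{-cm}$, there are at least $m/2$ values $i\in[m,2m]$ such that $i$ is $G$-regular backwards and $j=j(i)$ is $G$-regular forwards. We claim that each of the words $w=\omega_{-i}\dots\omega_j$ is critical.

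For quadruples extending $w$, the temporal distance is the mixed difference of $\Delta_\omega$. By (3) and (15), it equals a mixed difference of $\Psi_{ij}$ on $\tilde K_{\sigma^{-i}\omega}\times K_{\sigma^j\omega}$, up to $O(|b|^{-2})$. Every such mixed difference occurs. For quadruples extending $vwx$, the two pairs of points have diameters at most $2^{1-|v|}$ and $2^{1-|x|}$.

Each seminorm in (10) is a supremum of moduli of linear forms, so we may compare them in one variable and then in the other. Hence $J(i,j)$, the largest mixed difference, and the supremum of the mixed second derivative of $\Psi_{ij}$ agree up to a factor $G^2$. With $t=|v|+|x|$, (18) now gives
$$|b|D(w)\ge c\alpha_1G^{-2}-C/|b|,\qquad|b|D(vwx)\le2^{-t-1}+C/|b|.$$
The first bound exceeds a fixed $\alpha>0$. Put $\theta=\max(1/2,\theta_1^{1/3})$. If $\theta^t\ge2C/|b|$, the second bound is at most $\theta^t$. If not, (1) gives
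$$|b|D(vwx)\le C|b|\theta^{3t}\le C|b|^{-1}\theta^t\le\theta^t.$$
So $w$ is critical. All these words lie in a window of length $O(\log|b|)$, and $\nu$ is stationary. Propositions 4 and 3 finish the proof. $\square$

### 4.4 Generic flows

We treat the forward half of Definition 4; the other half is symmetric. Fix $k_0$ with $2^{-k_0}<\lambda$. For $X\in\mathcal U$ write $F=F_{\bar e}$, a contraction with fixed point $z_*=V(\bar e)$.

**Proposition 6** (Sternberg [22]; see also [14]). *A germ of $C^\infty$ diffeomorphism at a fixed point, whose eigenvalues have moduli in $[\lambda,1/2]$, is $C^\infty$ conjugate to a polynomial automorphism $\Pi$ fixing $0$, all of whose iterates have degree at most $\log_2(1/\lambda)$.*

The conjugacy extends, by the formula $\Theta=\Pi^{-n}\circ\Theta\circ F^n$, to a smooth embedding $\Theta:B\to\mathbb R^N$ with $\Theta\circ F=\Pi\circ\Theta$. Call $X$ *algebraic* if, for every such $\Theta$, some nonzero polynomial of degree at most $k_0^2$ vanishes on $\Theta(K_{\bar e})$.

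**Lemma 5.** *If $X$ is not algebraic, the forward half of Definition 4 holds for all fields near $X$.*

*Proof.* Take a $\Theta$ for which no such polynomial exists. Let $\mathcal S$ be the space of polynomials in $\Theta$ of degree at most $k_0^2$. There are finitely many points $z_j\in K_{\bar e}$ with
$$\|\phi\|_{k_0}\le C\max_{j,j'}|\phi(z_j)-\phi(z_{j'})|\qquad(\phi\in\mathcal S).\tag{19}$$

Let $n$ be large; the constants below do not depend on it. Let $X'$ be close to $X$, and mark its objects with a prime. Let $\omega_t=e$ for $-n'\le t\le n$. If $n'$ is large enough and $X'$ close enough, given $n$, then $F'^{\,n}_\omega$ is within $2^{-k_0n}$ of $F^n$ in $C^{k_0}$. Likewise each $z_j$ is within $2^{-k_0n}$ of $K'_{\sigma^n\omega}$.

Let $f$ be constant on $K'_\omega$, with $\|f\|_{k_0}\le1$. Let $f_0$ be its Taylor polynomial of order $k_0-1$ at $z_*$ in the coordinates $\Theta$. Then $\phi=f_0\circ F^n$ belongs to $\mathcal S$ and has bounded norm. Apply (9) to $f-f_0$ at $z_*$, and use that $\|f_0\|_{k_0+1}\le C$. This gives
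$$\|f\circ F'^{\,n}_\omega-\phi\|_{k_0}\le C2^{-k_0n}.$$
Since $f\circ F'^{\,n}_\omega$ is constant on $K'_{\sigma^n\omega}$, the right side of (19) is at most $C2^{-k_0n}$. We can therefore fix $n$ so that
$$\|f\circ F'^{\,n}_\omega\|_{k_0}\le C2^{-k_0n}\le\lambda^n/2.$$

If $\omega_t=e$ for all $t\ge-n'$, this can be iterated. With (3), it yields $\lambda^{jn}|df(V'(\omega))|\le C2^{-j}\lambda^{jn}$ for all $j$. So $df(V'(\omega))=0$. If $\omega_t=e$ only for all large $t$, apply this to $f\circ F'^{\,t}_\omega$ and $\sigma^t\omega$ for a large $t$; the conclusion is the same. Such sequences give a dense subset of every $K'_\omega$. $\square$

**Lemma 6.** *Each $X_0\in\mathcal U$ has an open neighbourhood $\mathcal U_0$ and a finite dimensional space $\mathcal Y\subset\mathcal X$ such that the algebraic fields have Lebesgue measure zero in every slice $(X+\mathcal Y)\cap\mathcal U_0$.*

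*Proof.* Let $J_0$ be the dimension of the space of polynomials of degree at most $k_0^2$ on $\mathbb R^N$. Let $\mathcal O$ be the closed orbit of $X_0$ coded by $\bar e$. Choose $\omega^1,\dots,\omega^{J_0}$ equal to $e$ at all times $t\le0$ and at all large times, such that the points $y_j=\pi(\omega^j)$ lie on distinct orbits other than $\mathcal O$. This is possible because the coding has bounded multiplicity. The $y_j$ are transverse homoclinic points of $\mathcal O$.

Consider the compact disc in $W^u(\bar e)$ formed by the base points of the jets in $B$. Let $\mathcal C$ be the closure of its backward orbit. The map $F$ is determined by the field near $\mathcal C$. The forward orbit of $y_j$ eventually leaves $\mathcal C$, since backward images of the disc tend to $\mathcal O$.

We can therefore choose disjoint flow boxes
$$\{\varphi_t(y):\ y\in S_e\text{ close to }y_j,\ t_j\le t\le t_j+1\}$$
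which avoid $\mathcal C$, and such that the $j$-th box meets the closures of the chosen orbits only in its central segment. Use the coordinates $(\xi,\eta,t)$ in this box, so that $X_0=\partial_t$. Let $\mathcal Y$ be spanned, over all boxes, by the fields
$$\chi(t)\,\chi_0(\xi,\eta)\,\big(0,\ P_1(\xi),\ P_2(\xi)\big).$$
Here $P_1,P_2$ are polynomials of degree at most $R$, $\chi$ is a bump function with integral one, and $\chi_0$ is a cut-off equal to one near $y_j$.

Add $\epsilon$ times such a field to $X_0$. An orbit crossing the box near its centre is displaced by $\epsilon(0,P_1,P_2)+O(\epsilon^2)$. So, near $y_j$, the pair $(g_{\omega^j},A_{\omega^j})$ has first variation $-(P_1,P_2)$, modulo a constant in $A$. The jets at the other $y_{j'}$ do not change.

The intersection with $W^u(\bar e)$ has first variation $\delta\eta=-(\mathrm{Id}-g'h')^{-1}P_1(\xi)$, and the inverse exists by transversality. The other components of $V(\omega^j)$ vary by the derivatives of $-(P_1,P_2)$, plus terms linear in $\delta\eta$. Hence the map
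$$X\longmapsto\big(V(\omega^1),\dots,V(\omega^{J_0})\big)\in B^{J_0}\tag{20}$$
is a submersion in the directions of $\mathcal Y$ at $X_0$.

The invariant manifolds of a closed orbit, and the functions $A$ on them, depend smoothly on finitely many parameters and continuously on the field. So (20) is a submersion on every slice of a small neighbourhood $\mathcal U_0$. We also take $\mathcal U_0$ so small that the boxes avoid the set $\mathcal C$ of each of its fields. Then all fields in one slice have the same map $F$, and we use a single $\Theta$ for them.

If a field of the slice is algebraic, its image $(z_j)$ under (20) satisfies $\det(\Theta(z_j)^\beta)=0$, where $\beta$ runs over the multi-indices with $|\beta|\le k_0^2$. This determinant is a nonzero polynomial in the points $\Theta(z_j)$, so it vanishes on a null subset of $B^{J_0}$. The preimage of a null set under a submersion is null. $\square$

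*Proof of Theorem 1.* Consider the fields of $\mathcal U_0$ that have no neighbourhood on which the forward half of Definition 4 holds. They form a relatively closed, hence Borel, set. They are algebraic by Lemma 5, so $\mathcal Y$ is a probe and the set is Haar-null. The same applies with time reversed, after shrinking $\mathcal U_0$. By Theorem 2, the continuation of $\Lambda$ is stably exponentially mixing outside a Haar-null subset of $\mathcal U_0$.

Let $O$ run over the finite unions of members of a countable basis of $M$. The fields whose maximal invariant set in $\overline O$ is a basic set contained in $O$ form an open subset of $\mathcal X$. Every basic set of every field arises from some $O$. Since $\mathcal X$ is separable, each of these open sets is covered by countably many neighbourhoods $\mathcal U_0$. Proposition 1 gives the first assertion.

A field of $\mathcal A^\infty$ has finitely many pieces in its spectral decomposition. By $\Omega$-stability [12], the pieces of nearby fields are their continuations. So the fields whose nontrivial pieces are all stably exponentially mixing form an open subset of $\mathcal A^\infty$. Its complement in $\mathcal A^\infty$ is Haar-null by the first assertion, and it is dense by Proposition 1. $\square$
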